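\documentclass[reqno,a4paper,10pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\def\A{\mathbb{A}}
\def\Oo{\mathcal{O}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\GSp{{\rm GSp}}
\def\PGSp{{\rm PGSp}}
\def\SO{{\rm SO}}
\def\tr{{\rm tr\,}}

\begin{document}
\title[Common Bessel models]{Common Bessel models and the degree four and degree five $L$-functions for $\GSp(4)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I prove that two cuspidal representations of a quasi-split group $\SO_m$, $m\geq 5$, which are generic for the same character, have nonzero Bessel periods against a single cuspidal representation of some $\SO_{m-3}$. For $\GSp(4)$ over any number field this has two consequences. Any two tempered-type degree five $L$-functions have infinitely many common $\PGL_2$ twists that do not vanish at the center. Any two symplectic degree four $L$-functions have infinitely many common dihedral twists that do not vanish at the center. The proof uses a Rankin--Selberg integral that does not unfold to a unique model, and it needs no estimate for any $L$-function.
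\end{abstract}
\maketitle

\section{Introduction}

Andrianov and Kalinin~\cite{AK} represented the standard $L$-function of a Siegel modular form by integrating the form against a theta series and an Eisenstein series. Piatetski-Shapiro and Rallis~\cite{PSR} saw in this an Euler product that comes from a model which is not unique. For $\GSp_4$, File~\cite{File} modified the theta series so that the integral unfolds to the Bessel model. His integral depends on a quadratic field $E$ and a Hecke character $\nu$ of $E$, and it represents a twist of the degree five $L$-function of $\pi$ only when the $(E,\nu)$ Bessel period of $\pi$ is nonzero. The same hypothesis underlies Furusawa's work on special values~\cite{Fur}. It is a deep one, since it forces a central value of degree eight to be nonzero~\cite{JZ,FM}.

For one representation, a nonzero Bessel period can be sought in the Fourier expansion. For two representations the Fourier expansion gives no reason why the same period should be nonzero on both. The series that compares the periods of two forms is their Rankin convolution. It was studied in degree two by Maass~\cite{Maass}, and its Fourier--Jacobi analogue was studied by Kohnen and Skoruppa~\cite{KS}. It has a functional equation, but its coefficients are sums of products of periods. No positivity or Euler product is available to show that a given part of it is nonzero.

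In this paper I show that two generic cuspidal representations always have a Bessel model in common. The argument works for every quasi-split orthogonal group $\SO_m$ with $m\geq5$. The case $m=5$ concerns the degree four $L$-function for $\GSp_4$, and the case $m=6$ concerns the degree five $L$-function.

Here is the earlier work that I know to be closest. Blomer, Li, and Miller~\cite{BLM} found nonvanishing $\GL_2$ twists of a fixed self-dual form on $\GL_4$. Jiang and Zhang~\cite{JZ2} treated character twists for unitary groups in at most four variables. Radziwi\l\l\ and Yang~\cite{RY} treated Dirichlet twists for $\GL_4$, and Li, Li, and Lin~\cite{LLL} obtained simultaneous nonvanishing for a $\GL_3$ and a $\GL_1$ $L$-function. For Siegel modular forms, Blomer and Das~\cite{BD} proved joint nonvanishing of the degree four and degree five $L$-functions as the Siegel form varies. Paul, Pitale, Saha, and Schmidt~\cite{PPSS} studied $\GL_2$ twists of one degree five $L$-function by means of the refined Gan--Gross--Prasad conjecture. The products considered below are much larger than in these works, relative to the family. Over $\mathbb{Q}$ there are roughly $M^2$ twists of level up to $M$ with bounded archimedean type, while the product in Theorem~\ref{thm2} has degree twenty and conductor about $M^{10}$.

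The proof has two steps. First, the Rankin convolution of two generic forms has a degenerate term made of Whittaker functions. Varying the data away from a finite set of places isolates this term, so the convolution is nonzero. Second, at the remaining places I choose vectors attached to two regular nilpotent elements whose difference has rank two. The functional equation exchanges the two isotropic eigenlines of this difference with nonzero eigenvalue. The Whittaker term lies at one of them. At the other, only Bessel periods against cusp forms can occur.

Several ingredients are borrowed. The test vectors are those of Rodier~\cite{Rod}, often called Howe vectors. Choosing them by coadjoint geometry follows Nelson and Venkatesh~\cite{NV}. Comparing two expansions of one period is the method of Reznikov~\cite{Rez} and of~\cite{BLM}. Munshi~\cite{Mun} used a Rankin convolution of half-integral weight forms to get infinitely many simultaneous nonvanishing twists from a given one.

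The method has limits. It gives no control at the archimedean places, so the twists in Theorem~\ref{thm2} may be Maass forms. For this reason it does not answer File's question about algebraicity. Also, holomorphic Siegel modular forms are not generic, so they are covered by Theorems~\ref{thm2} and~\ref{thm3} but not by Theorem~\ref{thm1}.

\section{Summary of Results}

Let $F$ be a number field. Let $V$ be a quadratic space over $F$ of dimension $m\geq5$ such that $G=\SO(V)$ is quasi-split, and let $V_1$ be the complement of a hyperbolic plane in $V$. An anisotropic vector $\xi\in V_1$ determines a Fourier coefficient $\phi^\xi$ of a cusp form $\phi$, and a special orthogonal group $H_\xi$ in $m-3$ variables. Let $\sigma$ be a cuspidal representation of $H_\xi(\A)$. Say that $\pi$ has a \emph{$(\xi,\sigma)$ Bessel model} if
\[
\int\limits_{H_\xi(F)\backslash H_\xi(\A)}\phi^\xi(h)\,\overline{\varphi(h)}\,dh\neq0
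\]
for some $\phi\in\pi$ and $\varphi\in\sigma$. Section~\ref{groups} defines these objects, the generic character $\psi_U$, and the good places. All but finitely many places are good.

\begin{maintheorem}\label{thm1}
Let $\pi_1$ and $\pi_2$ be $\psi_U$-generic cuspidal representations of $G(\A)$. Let $S$ be a finite set of good places, and let $v_0\in S$ have residue characteristic $p$. For $v\in S\setminus\{v_0\}$ let $d_v\in F_v^\times$. There exist an anisotropic $\xi\in V_1$ and a cuspidal representation $\sigma$ of $H_\xi(\A)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item Both $\pi_1$ and $\pi_2$ have a $(\xi,\sigma)$ Bessel model.
\item $(\xi,\xi)$ has odd valuation at $v_0$, and lies in $d_vF_v^{\times2}$ for the other $v\in S$.
\item $\sigma_{v_0}$ is supercuspidal, and some pro-$p$ subgroup acts nontrivially on it.
\end{enumerate}
\end{maintheorem}

When $m=5$ the group is $\PGSp_4$ and $\sigma$ is a character of an anisotropic torus. So for any two generic cuspidal representations of $\PGSp_4(\A)$ there are infinitely many pairs $(E,\nu)$ for which File's hypothesis holds for both.

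Call an automorphic representation of $\GL_d(\A)$ \emph{orthogonal of degree $d$} if it is an isobaric sum of distinct unitary cuspidal representations whose partial symmetric square $L$-functions have a pole at $s=1$. Define \emph{symplectic} in the same way with the exterior square. Suppose that a cuspidal representation of $\GSp_4(\A)$ is of tempered type, meaning that it is of general or Yoshida type in Arthur's classification. Then its degree five $L$-function is that of an orthogonal representation. If the central character is trivial, its degree four $L$-function is that of a symplectic representation~\cite{Art,GT}. This applies to every Siegel eigen cusp form of full level that is not a Saito--Kurokawa lift.

\begin{maintheorem}\label{thm2}
Let $\Pi_1$ and $\Pi_2$ be orthogonal, either both of degree five, or both of degree six with the same central character. There are infinitely many cuspidal representations $\rho$ of $\PGL_2(\A)$ such that
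\[
L(\tfrac12,\Pi_1\times\rho)\,L(\tfrac12,\Pi_2\times\rho)\neq0 .
\]
\end{maintheorem}

\begin{maintheorem}\label{thm3}
Let $\Pi_1$ and $\Pi_2$ be symplectic of degree four. There are infinitely many quadratic fields $E/F$ having a character $\nu$ of $\A_E^\times/E^\times\A^\times$ such that
\[
L(\tfrac12,\Pi_1\times{\rm AI}(\nu))\,L(\tfrac12,\Pi_2\times{\rm AI}(\nu))\neq0 ,
\]
where ${\rm AI}$ is automorphic induction. The completions of $E$ may be prescribed at any finite set of finite places not dividing $2$.
\end{maintheorem}

No condition is imposed on ramification or on the archimedean components. Section~\ref{eis} treats the global integral and its functional equation. Sections~\ref{nilp} and~\ref{vectors} construct the local data. Section~\ref{nonzero} shows that the integral is nonzero for these data. The theorems are proved in Sections~\ref{proof1} and~\ref{proof2}.

\section{Notation}

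Write $\A$ for the adeles of $F$, and fix a nontrivial character $\psi$ of $F\backslash\A$. For a finite set of places $S$ write $\A=F_S\times\A^S$ and $g=g_Sg^S$. At a finite place $v$, the symbols $\Oo$, $\mathfrak p$, and $\varpi$ denote the integers, the maximal ideal, and a uniformizer. The subscript $v$ is often dropped. For an algebraic group $H$ put $[H]=H(F)\backslash H(\A)$. Compact groups and the quotients $[H]$ for unipotent $H$ have volume one.

A cuspidal representation is the space of smooth vectors in an irreducible closed subspace of the cuspidal $L^2$ space. It is stable under the whole adelic group, and its elements are rapidly decreasing.

\section{Orthogonal Groups}\label{groups}

Put $r=\lfloor(m-1)/2\rfloor\geq2$. Choose mutually orthogonal hyperbolic pairs $e_j,e_{-j}$ in $V$, for $1\leq j\leq r$, with $(e_j,e_{-j})=1$. Put $e=e_1$. For $0\le j\le r$ let $V_j$ be the orthogonal complement of the first $j$ pairs, and let $G_j=\SO(V_j)$. The space $V_r$ has an orthogonal basis consisting of a vector $e_{r+1}$ and, when $m$ is even, a second vector $e'$.

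The Lie algebra $\mathfrak g$ of $G$ is spanned by the maps
\[
a\wedge b:\ x\mapsto(b,x)a-(a,x)b .
\]
On ${\rm End}(V)$ put $\langle Z,Z'\rangle=\frac12\tr(ZZ')$. Then
\begin{equation}\label{pair}
\langle Z,a\wedge b\rangle=(b,Za)\qquad(Z\in\mathfrak g).
\end{equation}
For $b\in V_j$ let $n_j(b)=\exp(e_j\wedge b)$. These elements form a group $N_j\cong V_j$, and $U=N_1\cdots N_r$ is the unipotent radical of a Borel subgroup $B$. Let $\bar B$ be the opposite Borel subgroup, which stabilizes the flag of the $e_{-j}$.

Define a cocharacter by $t(\tau)e_{\pm j}=\tau^{\pm(r+1-j)}e_{\pm j}$ for $j\leq r$, with $t(\tau)$ trivial on $V_r$. It grades ${\rm End}(V)$, and ${\rm Lie}\,U$ is the part of $\mathfrak g$ of positive degree. The element
\[
Y=\sum_{j=1}^re_{j+1}\wedge e_{-j}
\]
is regular nilpotent of degree $-1$, and $Ye_j=e_{j+1}$ for $1\le j\leq r$.

\subsection{Whittaker Coefficients}
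Put $\psi_U(u)=\psi(\langle Y,u\rangle)$. This is a generic character of $[U]$, and $\psi_U(n_j(b))=\psi((e_{j+1},b))$. For $0\leq j\leq r$ define
\[
\phi^{(j)}(g)=\int\limits_{[N_1\cdots N_j]}\phi(ug)\,\psi_U^{-1}(u)\,du .
\]
A cuspidal representation $\pi$ is $\psi_U$-generic if $\phi^{(r)}\neq0$ for some $\phi\in\pi$.

Let $Q_j$ be the stabilizer of $e_{j+1}$ in $G_j$. Then $Q_j=G_{j+1}N_{j+1}$ for $j<r$, and $Q_r=1$. These groups are unimodular, and $\phi^{(j)}$ is left $Q_j(F)$ invariant.

\subsection{Bessel Coefficients}
Write $N=N_1$ and $n(b)=n_1(b)$. Let $a(\tau)$ multiply $e_{\pm1}$ by $\tau^{\pm1}$ and fix $V_1$. The stabilizer of the line $Fe$ is the parabolic subgroup $P=a(\GL_1)\,Q_0$. For $\xi\in V_1$ let $H_\xi$ be the stabilizer of $\xi$ in $G_1$, and put
\[
\phi^\xi(g)=\int\limits_{[N]}\phi(n(b)g)\,\psi^{-1}((\xi,b))\,db .
\]
If $\xi$ is anisotropic, then $H_\xi=\SO(W_\xi)$, where $W_\xi=\xi^\perp\cap V_1$. When $m=5$, the group $P$ is the Siegel parabolic subgroup of $\PGSp_4$, and $H_\xi N$ is the usual Bessel subgroup.

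\begin{defn}
A finite place $v$ is good if $v\nmid2$, $\psi_v$ has conductor $\Oo$, and the lattice $\Lambda\subset V\otimes F_v$ spanned by the chosen basis is self-dual.
\end{defn}

At a good place put $\Lambda_j=\Lambda\cap(V_j\otimes F_v)$, and let $K_v$ be the stabilizer of $\Lambda$. Then $G(F_v)=P(F_v)K_v$.

\section{The Global Integral}\label{eis}

Let $\phi_1\in\pi_1$ and $\phi_2\in\pi_2$. Define
\[
C(g)=\int\limits_{[Q_0]}\phi_1(qg)\,\overline{\phi_2(qg)}\,dq .
\]
The quotient $[Q_0]$ has finite volume because $G_1$ is semisimple. So $C$ is bounded and smooth. It is left invariant under $Q_0(\A)$ and $a(F^\times)$, and $C(a(\tau)g)$ decreases rapidly as $|\tau|\to\infty$.

Let $D$ be a compact subgroup of $\A^\times$. For a character $\eta$ of $D$ put
\[
C_\eta(g)=\int\limits_DC(a(\tau)g)\,\eta^{-1}(\tau)\,d\tau .
\]

\begin{prop}\label{reflect}
If $C_\eta$ is not identically zero, then neither is $C_{\eta^{-1}}$.
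\end{prop}

\begin{proof}
Fix a maximal compact subgroup $\mathbf K$ with $G(\A)=P(\A)\mathbf K$. Let $\omega$ be a unitary Hecke character. Let ${\rm Ind}(\omega,z)$ be the space of smooth $\mathbf K$-finite functions with
\[
f(a(\tau)qg)=\omega(\tau)|\tau|^{z+(m-2)/2}f(g)\qquad(q\in Q_0(\A)).
\]
For a standard section $f$ let $E(z,f,g)$ be its Eisenstein series, and put
\[
I(z,f)=\int\limits_{[G]}\phi_1(g)\,\overline{\phi_2(g)}\,E(z,f,g)\,dg .
\]
This is meromorphic in $z$. For ${\rm Re}(z)\gg0$ it unfolds to
\[
I(z,f)=\int\limits_{\mathbf K}f(k)\int\limits_{F^\times\backslash\A^\times}C(a(\tau)k)\,\omega(\tau)|\tau|^{z-(m-2)/2}\,d^\times\tau\,dk .
\]
The inner integral is continuous in $k$ and transforms under $P(\A)\cap\mathbf K$ inversely to $f$. Hence it vanishes for all $k$ exactly when $I(z,f)=0$ for all $f$. By Fourier inversion on $F^\times\backslash\A^\times$, we have $C_\eta=0$ if and only if $I(z,f)=0$ for all $z$, all $f$, and all $\omega$ with $\omega|_D=\eta^{-1}$.

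The functional equation of the Eisenstein series is $E(z,f,g)=E(-z,M(z)f,g)$, where $M(z)$ maps ${\rm Ind}(\omega,z)$ to ${\rm Ind}(\omega^{-1},-z)$ \cite{MW}. So the last condition is unchanged when $\eta$ is replaced by $\eta^{-1}$.
\end{proof}

\section{A Pair of Nilpotent Elements}\label{nilp}

In this section $v$ is a good place and all spaces are over $F_v$. Suppose that $y$ is isotropic and $Yy$ is anisotropic. Since $(y,Yy)=0$, the space
\[
\mathcal W_y=\{y,Yy\}^\perp/F_vy
\]
is nondegenerate of dimension $m-3$. The alternating form $(b,Ya)$ descends to $\mathcal W_y$. Let $Y_y$ be the skew endomorphism of $\mathcal W_y$ defined by $(b,Y_ya)=(b,Ya)$.

\begin{prop}\label{pairprop}
There exist an isotropic vector $y$ and an element $u\in U(F_v)\cap K_v$ such that $s=(e,y)\neq0$ and
\[
Y-e\wedge y=uYu^{-1}.
\]
They may be chosen to satisfy either one of the following conditions.
\begin{enumerate}[\rm(a)]
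\item $(Yy,Yy)$ lies in a given class in $F_v^\times/F_v^{\times2}$.
\item $(Yy,Yy)$ has odd valuation, $Y_y\neq0$, and $Y_y$ preserves no nonzero totally isotropic subspace of $\mathcal W_y$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\ell=2r+1$ and $R(\lambda)=(\lambda-Y)^{-1}$. The vectors $e,Ye,\dots,Y^{2r}e$ are a basis of a nondegenerate subspace $V^\circ$. This is $V$ for odd $m$ and $e'^\perp$ for even $m$. One has
\[
(e,R(\lambda)e)=c\lambda^{-\ell},\qquad c=(-1)^r(e_{r+1},e_{r+1})\in\Oo^\times .
\]
For $y\in V^\circ$ define
\begin{align*}
A(\lambda)&=\lambda^\ell\bigl(1+(y,R(\lambda)e)\bigr)=\lambda^\ell+\sum_{j=0}^{2r}(y,Y^je)\lambda^{2r-j},\\
\beta_y(\lambda)&=c\lambda^\ell(y,R(\lambda)y)=c\sum_{j=0}^{2r}(y,Y^jy)\lambda^{2r-j}.
\end{align*}
The map $y\mapsto A$ is a bijection from $V^\circ$ to the monic polynomials of degree $\ell$. The coefficient of $\lambda^{2r}$ in $A$ is $s$.

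\emph{Step 1: the characteristic polynomial.} The operator $e\wedge y$ has rank at most two, so
\[
\det(1+R\cdot e\wedge y)=\bigl(1+(y,Re)\bigr)\bigl(1-(e,Ry)\bigr)+(y,Ry)(e,Re).
\]
The adjoint of $R(\lambda)$ is $-R(-\lambda)$. Therefore
\begin{equation}\label{det}
\det(\lambda-Y+e\wedge y\mid V^\circ)=\lambda^{-\ell}\bigl(\beta_y(\lambda)-A(\lambda)A(-\lambda)\bigr).
\end{equation}
The left side is a polynomial and $\deg\beta_y<\ell$. So $\beta_y$ is the remainder of $A(\lambda)A(-\lambda)$ modulo $\lambda^\ell$.

Let $\mathcal P$ be the space of even polynomials of degree at most $2r-2$. Suppose that $\beta\in\mathcal P$ and
\begin{equation}\label{norm}
A(\lambda)A(-\lambda)=\beta(\lambda)-\lambda^{2\ell}.
\end{equation}
Then $\beta_y=\beta$, and \eqref{det} shows that $Y-e\wedge y$ is nilpotent on $V^\circ$. It kills $e'$, so it is nilpotent on $V$. Let $\epsilon$ be the coefficient of $\lambda^{2r-2}$ in $\beta$. Comparing the coefficients of $\lambda^{2r}$ and $\lambda^{2r-2}$ in $\beta_y=\beta$ gives
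\begin{equation}\label{lead}
(y,y)=0,\qquad(Yy,Yy)=-\epsilon/c .
\end{equation}

\emph{Step 2: solving \eqref{norm}.} Write $\beta=1+\gamma$ and $A=\lambda^\ell+1+\alpha_++\alpha_-$. Here $\alpha_+$ is even, $\alpha_-$ is odd, and both have degree at most $2r$. Equation \eqref{norm} becomes
\[
2\alpha_+-2\lambda^\ell\alpha_-+\alpha_+^2-\alpha_-^2=\gamma .
\]
The linear part of the left side is an isomorphism onto the even polynomials of degree at most $4r$. By the inverse function theorem there is a solution given by convergent power series in $\gamma$, on a polydisc about $0$ in $\mathcal P$.

To first order $\alpha_+=\gamma/2$ and $\alpha_-=0$. Write $\gamma=\sum_{i<r}\gamma_i\lambda^{2i}$. The coefficient of $\lambda^{2r}$ then gives
\[
s=-\frac18\sum_{i=1}^{r-1}\gamma_i\gamma_{r-i}+(\text{terms of degree at least three}).
\]
This power series is nonzero because $r\geq2$. Hence $s\neq0$ on a dense subset of the polydisc. So $s\neq0$ is compatible with any open condition on $\gamma$ that is met arbitrarily near $0$.

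\emph{Step 3: the two conditions.} For (a), require $-\epsilon/c$ to lie in the given class and use \eqref{lead}.

For (b), require the valuation of $\epsilon$ to be positive and prime to $2r-2$, and require $|\gamma_i|\leq|\epsilon|$ for all $i$. Then $(Yy,Yy)$ has odd valuation, and the Newton polygon shows that $\beta$ is irreducible of degree $2r-2$.

Let $\lambda$ be a root of $\beta$, so $\lambda\neq0$, and put $x=R(\lambda)y$. Then $(y,x)=0$ and $Yx=\lambda x-y$. It follows that $(Yy,x)=0$. The vector $x$ is not proportional to $y$, because $Yy$ is anisotropic. So $\lambda$ is an eigenvalue of $Y_y$. Thus the characteristic polynomial of $Y_y$ is $\beta/\epsilon$ when $m$ is odd, and $\lambda\beta/\epsilon$ when $m$ is even.

It follows that $\mathcal W_y$ is the orthogonal direct sum of the kernel and the image of $Y_y$. The only invariant subspaces are these two, $0$, and $\mathcal W_y$. All of them are nondegenerate, which proves (b).

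\emph{Step 4: the element $u$.} The element $e\wedge y$ lies in ${\rm Lie}\,B$. By Kostant's theorem \cite[\S1.2]{Kos}, the group $U$ acts simply transitively on each fiber of the map from $Y+{\rm Lie}\,B$ to the adjoint quotient. Both $Y$ and $Y-e\wedge y$ are nilpotent, so $Y-e\wedge y=uYu^{-1}$ for a unique $u\in U$. By uniqueness $u\in U(F_v)$.

This equation is preserved when $y$ is replaced by $\tau^{r+1}t(\tau)y$ and $u$ by $t(\tau)ut(\tau)^{-1}$. The replacement multiplies $s$ by $\tau$ and $(Yy,Yy)$ by a square. Up to isometry it multiplies $Y_y$ by $\tau$. For small $\tau$ it brings $u$ into $K_v$.
\end{proof}

From now on $S$, $v_0$, and $d_v$ are as in Theorem~\ref{thm1}. At each $v\in S$ fix $y$, $u$, and $s$ as in Proposition~\ref{pairprop}. Use (b) at $v_0$, and use (a) with the class of $d_v$ at the other places. Put
\[
X=e\wedge y=Y-uYu^{-1}\in\mathfrak g(\Oo).
\]
Then $Xe=se$ and $Xy=-sy$, and $X$ vanishes on $\{e,y\}^\perp$.

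\section{Test Vectors}\label{vectors}

For $v\in S$ and $n\geq1$ let $K_v(n)$ be the group of $k\in K_v$ with $k\equiv1\bmod\varpi^n$. Each $Z\in\mathfrak g(\Oo)$ defines a character of $K_v(n)$ by
\[
\chi_Z(k)=\psi_v(\varpi^{-2n}\langle Z,k-1\rangle)=\psi_v(\varpi^{-2n}\langle Z,k\rangle).
\]
It depends only on $k$ modulo $\varpi^{2n}$. For $g\in K_v$ one has $\chi_Z(g^{-1}kg)=\chi_{gZg^{-1}}(k)$. By \eqref{pair}, for $b\in\varpi^n\Lambda_j$ and $\tau\in1+\mathfrak p^n$,
\begin{equation}\label{values}
\begin{aligned}
\chi_Z(n_j(b))&=\psi_v\bigl(\varpi^{-2n}(b,Ze_j)\bigr),\\
\chi_Z(a(\tau))&=\psi_v\bigl(\varpi^{-2n}(\tau-1)(e_{-1},Ze)\bigr).
\end{aligned}
\end{equation}
Also $2\langle X,k\rangle=(y,ke)-(k^{-1}e,y)$, so
\begin{equation}\label{trivial}
\chi_X=1\quad\text{on }K_v(n)\cap Q_0(F_v).
\end{equation}

Let $K(n)=\prod_{v\in S}K_v(n)$, and use the same notation for products of characters over $S$. Put $t_0=(t(\varpi_v^{-2n}))_{v\in S}$. Let $\mathcal V_1\subset\pi_1$ be the subspace on which $K(n)$ acts by $\chi_Y$. Let $\mathcal V_2\subset\pi_2$ be the subspace on which it acts by $\chi_{Y-X}$. Both are stable under $G(\A^S)$. For $\phi_i\in\mathcal V_i$ the product $\phi_1\overline{\phi_2}$ transforms under $K(n)$ by $\chi_X$.

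\begin{lem}\label{howe}
For all large $n$ there are $\phi_i\in\mathcal V_i$ with $\phi_i^{(r)}(t_0)\neq0$, for $i=1,2$.
\end{lem}

\begin{proof}
Choose $\phi\in\pi_i$ with $\phi^{(r)}(1)\neq0$, and take $n$ so large that $K(n)$ fixes $\phi$. Put
\[
\phi_\circ=\int\limits_{K(n)}\chi_Y^{-1}(k)\,\pi_i(kt_0^{-1})\phi\,dk .
\]
Use the factorization $K(n)=(K(n)\cap U)(K(n)\cap\bar B)$. The character $\chi_Y$ is trivial on the second factor, and conjugation by $t_0$ carries that factor into $K(n)$. So the integral may be taken over the first factor. There $\chi_Y(k)=\psi_U(t_0kt_0^{-1})$. Hence $\phi_\circ^{(r)}(t_0)=\phi^{(r)}(1)\neq0$.

For $i=1$ take $\phi_1=\phi_\circ$. For $i=2$ take $\phi_2=\pi_2(u)\phi_\circ$. This vector transforms by $\chi_{uYu^{-1}}=\chi_{Y-X}$, and $\phi_2^{(r)}(t_0)=\psi_U(t_0ut_0^{-1})\phi_\circ^{(r)}(t_0)$.
\end{proof}

The next lemma describes $\chi_Y$ as seen from the second eigenline of $X$. Let $\zeta\in V_1\otimes F_v$ be anisotropic and let $L\subset W_\zeta$ be totally isotropic. Let $N_L$ be the subgroup of $H_\zeta$ acting trivially on $L$, $L^\perp/L$, and $W_\zeta/L^\perp$, where complements are taken in $W_\zeta$. For $m\geq6$ the unipotent radical of every maximal parabolic subgroup of $H_\zeta$ has this form.

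\begin{lem}\label{local}
The following holds for all large $n$ and all $v\in S$. Let $k\in K_v$, $Z=kYk^{-1}$, and $\zeta\in\Lambda_1$. Suppose that, modulo $\varpi^n$,
\begin{equation}\label{cong}
kXk^{-1}e\equiv-se,\qquad(\zeta,b)\equiv(Ze,b)\quad\text{for all }b\in\Lambda_1 .
\end{equation}
Then $(\zeta,\zeta)\in(Yy,Yy)F_v^{\times2}$. If $v=v_0$, then $\chi_Z$ is nontrivial on $J=H_\zeta(F_v)\cap K_v(n)$, and also on $J\cap N_L$ for every nonzero totally isotropic $L\subset W_\zeta$.
\end{lem}

\begin{proof}
Suppose that one of the assertions fails at some $v$ for data $k_n,Z_n,\zeta_n$, with $n\to\infty$. By compactness assume that these converge to $k,Z,\zeta$. Then $k^{-1}e$ is an eigenvector of $X$ with eigenvalue $-s$, so it is a multiple of $y$. Also $Ze\in\zeta+F_ve$. Therefore
\[
(\zeta,\zeta)=(Ze,Ze)\in(Yy,Yy)F_v^{\times2}.
\]
Square classes are open, so the first assertion does not fail.

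Now let $v=v_0$. The element $k$ induces an isometry from $\mathcal W_y$ to $\{e,\zeta\}^\perp/F_ve\cong W_\zeta$. It carries $Y_y$ to the endomorphism $Z'$ of $W_\zeta$ given by $(b,Z'a)=(b,Za)$.

Take $a,b\in W_{\zeta_n}\cap\Lambda$ and $x\in\Oo$, and put $T=\varpi^nx\,a\wedge b$. The element $(1+T/2)(1-T/2)^{-1}$ lies in $H_{\zeta_n}(F_v)\cap K_v(n)$ and is congruent to $1+T$ modulo $\varpi^{2n}$. So $\chi_{Z_n}$ takes the value $\psi_v(\varpi^{-n}x(b,Z_na))$ on it. This element lies in $N_L$ if $a\in L$ and $b\in L^\perp$.

If the second assertion fails, then $(b,Z_na)\in\mathfrak p^n$ for all such $a,b$. In the limit $Z'=0$, contrary to Proposition~\ref{pairprop}(b).

Suppose that the third assertion fails for subspaces $L_n$. Passing to a subsequence, assume that $L_n$ converges in a Grassmannian to a nonzero totally isotropic $L\subset W_\zeta$. Then $L_n^\perp$ converges to $L^\perp$. In the limit $(b,Z'a)=0$ for $a\in L$ and $b\in L^\perp$. This says that $Z'L\subset L$, again contrary to Proposition~\ref{pairprop}(b).
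\end{proof}

Fix $n$ large enough for both lemmas.

\section{Nonvanishing of the Global Integral}\label{nonzero}

For $\phi_i\in\mathcal V_i$, $0\leq j\leq r$, and $h\in G_j(\A)$ define
\[
\mathcal B_j(h)=\int\limits_{[Q_j]}\phi_1^{(j)}(qht_0)\,\overline{\phi_2^{(j)}(qht_0)}\,dq .
\]
In particular $\mathcal B_0(1)=C(t_0)$, and $\mathcal B_r(1)$ is a product of two Whittaker values.

The quotients $[Q_j]$ and $[G_j]$ have finite volume, except for $[Q_{r-1}]$ and $[G_r]$ when $V_r$ is a hyperbolic plane. In that case $G_r\cong\GL_1$ acts by mutually inverse characters on the top exterior powers of the two $U$-stable maximal isotropic subspaces. So $\phi_i(xhg)$ decreases rapidly in $h\in[G_r]$, uniformly for $x\in U(\A)$ and for $g$ in a compact set. In all cases, then, $\mathcal B_j$ converges absolutely, is continuous, and is left $Q_j(\A)$ invariant.

\begin{lem}\label{support}
For $1\leq j\leq r$ there is a constant $\kappa_j>0$ such that, for all $h^S\in G_j(\A^S)$,
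\[
\int\limits_{Q_j(F_S)\backslash G_j(F_S)}\mathcal B_j(h_Sh^S)\,dh_S=\kappa_j\,\mathcal B_j(h^S).
\]
\end{lem}

\begin{proof}
Assume $G_j\neq1$, since otherwise there is nothing to prove. Put $h'=t_0^{-1}h_St_0\in G_j(F_S)$, and suppose that $\mathcal B_j(h_Sh^S)\neq0$. Then $\phi_1^{(j)}(g)\neq0$ for some $g=qt_0h'h^S$ with $q\in Q_j(\A)$.

Let $v\in S$ and $b\in\varpi^n\Lambda_j$. Compute $\phi_1^{(j)}(g\,n_j(b))$ in two ways: by moving $n_j(b)$ to the left, and by \eqref{values}. This gives
\[
\psi_v\bigl(\varpi^{-2n}(e_{j+1},h'_vb)\bigr)=\psi_v\bigl(\varpi^{-2n}(e_{j+1},b)\bigr).
\]
Hence $h_v'^{-1}e_{j+1}\equiv e_{j+1}\bmod\varpi^n\Lambda_j$.

The orbit map from $G_j$ to the quadric through $e_{j+1}$ is smooth over $\Oo$, because its differential maps onto $e_{j+1}^\perp\cap\Lambda_j$. By Hensel's lemma
\[
h'\in Q_j(F_S)\,\bigl(K(n)\cap G_j(F_S)\bigr).
\]
On this set $\mathcal B_j(h_Sh^S)=\mathcal B_j(h^S)$. Indeed $t_0$ normalizes $Q_j$, and \eqref{trivial} applies since $G_j\subset Q_0$. The set is open and compact modulo $Q_j(F_S)$, so the lemma follows.
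\end{proof}

\begin{prop}\label{atom}
There are $\phi_1\in\mathcal V_1$ and $\phi_2\in\mathcal V_2$ with $C(t_0)\neq0$.
\end{prop}

\begin{proof}
By Lemma~\ref{howe}, $\mathcal B_r(1)\neq0$ for some pair. So it is enough to prove the following for $1\leq j\leq r$: if $\mathcal B_{j-1}(1)=0$ for all pairs in $\mathcal V_1\times\mathcal V_2$, then $\mathcal B_j(1)=0$ for all pairs.

Fix a pair. For $\xi\in V_j$ and $h\in G_j(\A)$ put
\[
c_i(\xi,h)=\int\limits_{[N_j]}\phi_i^{(j-1)}(n_j(b)ht_0)\,\psi^{-1}((\xi,b))\,db .
\]
Then $c_i(\delta\xi,\delta h)=c_i(\xi,h)$ for $\delta\in G_j(F)$. Consider the measure
\[
\mu=c_1(\xi,h)\,\overline{c_2(\xi,h)}\,dh\quad\text{on}\quad G_j(F)\backslash\bigl(V_j(F)\times G_j(\A)\bigr),
\]
with counting measure in $\xi$. By Parseval's identity and the Cauchy--Schwarz inequality, $\mu$ is a finite complex measure. Its total mass is $\mathcal B_{j-1}(1)$.

Let $b\in V_j(\A^S)$. The translate of $\phi_1$ by $n_j(b)$ still lies in $\mathcal V_1$. This translation multiplies $c_1(\xi,h)$ by $\psi\bigl(((h^S)^{-1}\xi,b)\bigr)$. By hypothesis the total mass remains zero. Thus the image of $\mu$ under the map
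\[
(\xi,h)\longmapsto(h^S)^{-1}\xi\in V_j(\A^S)
\]
has zero Fourier transform. So the image is the zero measure.

Restrict this image to the orbit $\Omega=G_j(\A^S)e_{j+1}$. The orbit is $\sigma$-compact, and it is Borel isomorphic to $Q_j(\A^S)\backslash G_j(\A^S)$. A rational vector in $\Omega$ is nonzero and has the same norm as $e_{j+1}$. By Witt's theorem it lies in $G_j(F)e_{j+1}$; this is also clear when $G_j=1$. So the preimage of $\Omega$ is $Q_j(F)\backslash G_j(\A)$. On it $\mu$ is given by
\[
\phi_1^{(j)}(ht_0)\,\overline{\phi_2^{(j)}(ht_0)}\,dh .
\]
By Fubini's theorem and Lemma~\ref{support}, its image in $Q_j(\A^S)\backslash G_j(\A^S)$ has density $\kappa_j\mathcal B_j(h^S)$. Therefore $\mathcal B_j(h^S)=0$ almost everywhere. By continuity $\mathcal B_j(1)=0$.
\end{proof}

\section{Proof of Theorem 1}\label{proof1}

Take $\phi_1$ and $\phi_2$ from Proposition~\ref{atom}.

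\subsection{Applying the Functional Equation}
Let $D=\prod_{v\in S}(1+\mathfrak p_v^n)$, and put
\[
\eta(\tau)=\chi_X(a(\tau))=\prod_{v\in S}\psi_v\bigl(\varpi^{-2n}s(\tau_v-1)\bigr).
\]
For $g\in G(\A)$ write $g_S\in P(F_S)k$ with $k\in\prod_{v\in S}K_v$. The group $Q_0$ is normal in $P$ with abelian quotient. Hence
\begin{equation}\label{equiv}
C(xg)=C(g\,k^{-1}xk)=\chi_{kXk^{-1}}(x)\,C(g)\qquad(x\in P(F_S)\cap K(n)).
\end{equation}
Taking $g=t_0$ and $k=1$ shows that $C_\eta(t_0)=C(t_0)\neq0$. By Proposition~\ref{reflect} there is a $g$ with $C_{\eta^{-1}}(g)\neq0$.

For this $g$, equation \eqref{equiv} shows three things. First, $C(g)\neq0$. Second, $\chi_{kXk^{-1}}(a(\tau))=\eta^{-1}(\tau)$ on $D$. Third, $\chi_{kXk^{-1}}$ is trivial on $N(F_S)\cap K(n)$. By \eqref{values} the last two facts give, at each $v\in S$,
\begin{equation}\label{second}
kXk^{-1}e\equiv-se\pmod{\varpi^n}.
\end{equation}

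\subsection{The Vector $\xi$}
Since $C$ is left $N(\A)$ invariant, assume that $g_Sk^{-1}$ lies in the Levi subgroup $a(\GL_1)G_1$. Parseval's identity gives
\[
C(g)=\sum_{\xi\in G_1(F)\backslash V_1}\ \int\limits_{H_\xi(F)\backslash G_1(\A)}\phi_1^\xi(hg)\,\overline{\phi_2^\xi(hg)}\,dh ,
\]
with absolute convergence. All the groups $H_\xi$ are unimodular. So, after multiplying $g$ on the left by an element of $G_1(\A)$, there is a $\xi$ with
\begin{equation}\label{inner}
\int\limits_{[H_\xi]}\Phi_1(h)\,\overline{\Phi_2(h)}\,dh\neq0,\qquad\Phi_i(h)=\phi_i^\xi(hg).
\end{equation}
This change of $g$ does not affect $k$.

Let $v\in S$. Write $g_v=a(\tau)wk$ with $w\in G_1(F_v)$, and put
\[
Z=kYk^{-1},\qquad\zeta=\varpi^{2n}\tau w^{-1}\xi .
\]
Choose $h\in H_\xi(\A)$ with $\Phi_1(h)\neq0$, and let $b\in\varpi^n\Lambda_1$. Computing $\phi_1^\xi(hg\,k^{-1}n(b)k)$ in two ways gives
\[
\psi_v\bigl(\varpi^{-2n}(\zeta,b)\bigr)=\chi_Z(n(b))=\psi_v\bigl(\varpi^{-2n}(Ze,b)\bigr).
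\]
Together with \eqref{second}, this shows that $\zeta\in\Lambda_1$ and that \eqref{cong} holds. By Lemma~\ref{local}, $(\xi,\xi)\in(Yy,Yy)F_v^{\times2}$. So $\xi$ is anisotropic, and (ii) holds.

If $m=5$, the discriminant of the plane $W_\xi$ has odd valuation at $v_0$, so $[H_\xi]$ is compact. If $m\geq6$, then $H_\xi$ is semisimple. In both cases the bounded functions $\Phi_i$ belong to $L^2([H_\xi])$.

\subsection{The Representation $\sigma$}
Now take $v=v_0$, and let $J$ be as in Lemma~\ref{local}. The group $J'=wJw^{-1}$ is an open pro-$p$ subgroup of $H_\xi(F_v)$. The function $\Phi_1$ transforms under it on the right by the character $\chi'(wxw^{-1})=\chi_Z(x)$. By Lemma~\ref{local}, $\chi'$ is nontrivial. It is also nontrivial on $J'\cap N_L$ for every nonzero totally isotropic $L\subset W_\xi\otimes F_v$.

Suppose that $L$ is defined over $F$. The constant term of $\Phi_1$ along $N_L$ at a point $h$ is unchanged when $h$ is multiplied on the right by an element of $N_{h_v^{-1}L}(F_v)$. It also transforms by $\chi'$ under $J'$. Hence it is zero, and $\Phi_1$ is cuspidal.

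The cuspidal subspace of $L^2([H_\xi])$ is a Hilbert sum of irreducible subspaces. By \eqref{inner} there is a summand $\sigma$ on which both $\Phi_1$ and $\Phi_2$ have nonzero projection. The translates $\pi_i(g)\phi_i$ then have nonzero $(\xi,\sigma)$ Bessel periods. This proves (i).

The projection of $\Phi_1$ shows that $\sigma_v$ contains a nonzero $\chi'$-eigenvector of $J'$. This vector has zero image in the Jacquet module along every $N_L$. The groups $N_L$ are permuted by conjugation, so the same is true of all its translates. These span $\sigma_v$, so $\sigma_v$ is supercuspidal. Since $\chi'\neq1$, this proves (iii). \qed

\section{Proofs of Theorems 2 and 3}\label{proof2}

Two known results are needed. The first is automorphic descent.

\begin{theorem}[Ginzburg, Rallis, and Soudry {\cite[Theorem 3.1]{GRS}}]\label{descent}
A symplectic representation of degree four is the weak functorial lift of a globally generic cuspidal representation of split $\SO_5(\A)$. An orthogonal representation of degree six with central character $\chi$ is the weak functorial lift of a globally generic cuspidal representation of the quasi-split $\SO_6(\A)$ with discriminant character $\chi$.
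\end{theorem}

The rational points of the maximal torus of the adjoint group act transitively on the generic characters of $[U]$. Conjugation by such a point preserves the weak lift. So the representations in Theorem~\ref{descent} may be taken to be $\psi_U$-generic.

The second result is one direction of the Gan--Gross--Prasad conjecture. For $m=5$ see also Furusawa and Morimoto~\cite{FM}.

\begin{theorem}[Jiang and Zhang {\cite[Theorem 5.7]{JZ}}]\label{ggp}
Let $\pi$ and $\sigma$ be cuspidal representations of $G(\A)$ and $H_\xi(\A)$ with generic global Arthur parameters. Let $\Pi$ and $\Sigma$ be their lifts to general linear groups. If $\pi$ has a $(\xi,\sigma)$ Bessel model, then $L(\frac12,\Pi\times\Sigma)\neq0$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm2}]
First let $\Pi_1$ and $\Pi_2$ have degree six and the same central character. By Theorem~\ref{descent} they come from $\psi_U$-generic cuspidal representations of the same group $\SO(V)$. Apply Theorem~\ref{thm1} with $S=\{v_0\}$, for any good place $v_0$.

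Here $H_\xi$ is the projective unit group of a quaternion algebra. The characters of $H_\xi(F_{v_0})$ are quadratic, so they are trivial on pro-$p$ subgroups. By (iii), $\sigma_{v_0}$ is supercuspidal and is not a character. Therefore $\sigma$ has a cuspidal Jacquet--Langlands transfer $\rho$ to $\PGL_2(\A)$, and $\rho_{v_0}$ is supercuspidal. In particular the parameter of $\sigma$ is generic. Theorem~\ref{ggp} gives $L(\frac12,\Pi_i\times\rho)\neq0$ for $i=1,2$. A given $\rho$ is ramified at only finitely many places, so varying $v_0$ produces infinitely many $\rho$.

Now let $\Pi_1$ and $\Pi_2$ have degree five, with central characters $\omega_1$ and $\omega_2$. Choose a quadratic character $\chi$ such that $\chi\omega_i$ is not a summand of $\Pi_i$ for either $i$. Then both $\Pi_i\boxplus\chi\omega_i$ are orthogonal of degree six with central character $\chi$. By the first case there are infinitely many $\rho$ with
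\[
L(\tfrac12,\Pi_i\times\rho)\,L(\tfrac12,\rho\otimes\chi\omega_i)\neq0\qquad(i=1,2).
\]
Every factor is holomorphic at $\frac12$, so none of them vanishes there.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Let $S_0$ be a finite set of finite places not dividing $2$. Let $F_v[x]/(x^2-d_v)$ be the algebra prescribed at $v\in S_0$. Take $m=5$ and $(e_3,e_3)=1$. Rescale $\psi$ by an element of $F^\times$ so that it has conductor $\Oo$ at the places of $S_0$. These places are then good.

By Theorem~\ref{descent}, $\Pi_1$ and $\Pi_2$ come from $\psi_U$-generic cuspidal representations of $G(\A)$. Apply Theorem~\ref{thm1} with $S=S_0\cup\{v_0\}$, where $v_0\notin S_0$ is good. The discriminant field of $W_\xi$ is
\[
E=F\bigl(\sqrt{(\xi,\xi)}\bigr).
\]
It has the prescribed completions and is ramified at $v_0$. We have $[H_\xi]\cong\A_E^\times/E^\times\A^\times$, so $\sigma$ is a character $\nu$ of this group. Its parameter is generic, and its lift to $\GL_2$ is ${\rm AI}(\nu)$. Theorem~\ref{ggp} shows that both central values are nonzero. Varying $v_0$ gives infinitely many fields $E$.
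\end{proof}

\end{document}
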